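\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\N}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bm}{\mathbf m}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\muSh}{\mu\mathit{Sh}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Bun}{\operatorname{Bun}}
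\newcommand{\Higgs}{\operatorname{Higgs}}
\newcommand{\Loc}{\operatorname{Locsys}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\IndCoh}{\operatorname{IndCoh}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\spec}{\mathrm{spec}}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Semistability in Betti geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group, and $\Sigma$ a compact Riemann surface. We prove that the Betti geometric Langlands equivalence takes the Harder--Narasimhan filtration of $T^*\Bun_G(\Sigma)$ to a filtration of coherent sheaves on the character stack by weights. In particular, for every group, genus and degree, microsheaves on the semistable part of the global nilpotent cone form the quasi-BPS category of $\check G$-local systems with nilpotent singular support. In genus one, this determines the image of the semistable automorphic category. The main step is a general extension theorem: over any coefficient ring of finite global dimension, microsheaves on a cotangent stack extend canonically across Kempf--Ness strata.
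\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $G$ be a connected complex reductive group with dual group $\check G$, and let $\Sigma$ be a compact Riemann surface of genus $g$. The Betti geometric Langlands correspondence was conjectured by Ben-Zvi and Nadler \cite{BZN} and proved by Gaitsgory, Raskin and their collaborators \cite{GLC1,GLC3,GLC5}. It is an equivalence
$$\LL_G:\Sh_\N(\Bun_G)\xrightarrow{\ \sim\ }\IndCoh_{\check\N}(\Loc_{\check G}).$$
On the left are sheaves with singular support in the global nilpotent cone $\N\subset\Higgs_G=T^*\Bun_G$. On the right are ind-coherent sheaves with nilpotent singular support on the derived stack of $\check G$-local systems. This paper determines what semistability means on the right.

\subsubsection{Semistable bundles on an elliptic curve}
For an elliptic curve $E$, let $j:G_E\hookrightarrow\Bun_G$ be the stack of semistable bundles of degree zero. Li and Nadler \cite{LN} computed $\Sh_\N(G_E)$ in terms of character sheaves. They proposed a functor from it to the spectral category, which they expected to be fully faithful and to agree with $\LL_G\circ j_!$. The corresponding full faithfulness statement for the cocenter of the affine Hecke category was proved in \cite{LNY}. This raises two questions. Which coherent sheaves come from semistable bundles? And what replaces $\Sh_\N(G_E)$ in higher genus?

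\subsubsection{Semistable Higgs bundles}
In genus one, a Higgs bundle is semistable exactly when its underlying bundle is. In higher genus the two notions differ, and mirror symmetry \cite{KW} points to the first. One is thus led to the category $\muSh_\N(\Higgs_G^{ss})$ of microsheaves on the semistable part of $\N$. When the moduli space is a manifold, its microsheaves compute its wrapped Fukaya category \cite{GPS,She}. Outside type A there are always strictly semistable points, and microsheaves on the stack serve as the definition of the A-model.

As Shende explains in \cite{She}, it has been unclear how these microsheaves fit into the Langlands correspondence, since Hecke operators do not preserve stability. A basic difficulty is that a microsheaf on an open subset of a cotangent bundle need not come from a sheaf.

\subsection{Main results}\label{ss:main}
Fix a maximal torus $T\subset G$ and a rational Weyl-invariant inner product on $X_*(T)\otimes\R$. Let $\fa$ be the span of the coroots, identified with its dual. By a \emph{cocharacter} of $G$ we will mean a nonzero $\lambda\in\fa$ that is integral for both $G$ and $\check G$. It determines parabolic subgroups $P_\lambda,\check P_\lambda$, in which its weights are non-negative, with Levi factors $M_\lambda,\check M_\lambda$. The \emph{slope} $\nu\in\fa$ of a $P_\lambda$-bundle or $M_\lambda$-bundle is the orthogonal projection of its rational degree.

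For $c\ge0$, let $\Higgs_G^{\le c}$ be the open substack of Higgs bundles such that $(\lambda,\nu)\le c|\lambda|$ for every $P_\lambda$-reduction of slope $\nu$ compatible with the Higgs field. Thus $\Higgs_G^{\le0}=\Higgs_G^{ss}$.

On the spectral side, the standard presentation of $\pi_1(\Sigma)$ gives a closed embedding $\iota:\Loc_{\check G}\to\check G^{2g}/\check G$. Put
$$n_\lambda=\sum_{\text{coroots }\alpha}\max\{0,(\alpha,\lambda)\}.$$

\begin{defn}
A coherent complex $\cA$ on $\Loc_{\check G}$ has \emph{width at most $c$} if, for every cocharacter $\lambda$ and every $\sigma\in\check M_\lambda^{2g}$, the $\lambda$-weights of the derived fiber of $\iota_*\cA$ at $\sigma$ are at most $g\,n_\lambda+c|\lambda|$. Let $\Coh_{\check\N}(\Loc_{\check G})^{\le c}$ be the category of such complexes with nilpotent singular support.
\end{defn}

\begin{thm}[Theorem~\ref{t:main}]\label{i:main}
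For every $G$, $\Sigma$ and $c\ge0$, there is a commutative square
$$\xymatrix{
\muSh_\N(\Higgs_G^{\le c})\ar[r]^-{\sim}\ar@{^{(}->}[d]_{e}&\Ind\big(\Coh_{\check\N}(\Loc_{\check G})^{\le c}\big)\ar@{^{(}->}[d]\\
\Sh_\N(\Bun_G)\ar[r]^-{\LL_G}_-{\sim}&\IndCoh_{\check\N}(\Loc_{\check G})
}$$
in which the top arrow is an equivalence, and $e$ is fully faithful and left adjoint to restriction.
\end{thm}

The automorphic half of this statement holds with general coefficients. For the diagram $\Bun_G\xleftarrow{p}\Bun_{P_\lambda}\xrightarrow{q}\Bun_{M_\lambda}$, put $\CT_{\lambda,!}=q_!p^*$ and $\CT_{\lambda,*}=q_*p^!$. A superscript $\nu$ denotes restriction to the components of slope $\nu$. Define
$$\cW^{\le c}=\{\cF\in\Sh_\N(\Bun_G):\ \CT^\nu_{\lambda,!}\cF=0\text{ whenever }(\lambda,\nu)>c|\lambda|\}.$$

\begin{thm}[Theorem~\ref{t:aut}]\label{i:aut}
Over any commutative ring of finite global dimension, restriction is an equivalence $\cW^{\le c}\to\muSh_\N(\Higgs_G^{\le c})$. In particular, every nilpotent microsheaf on the semistable locus comes from a nilpotent sheaf on $\Bun_G$.
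\end{thm}

This rests on an extension theorem for microsheaves on an arbitrary smooth quotient stack (Theorem~\ref{t:ext}).

\begin{rmk}
\begin{enumerate}
\item The function $\lambda\mapsto g\,n_\lambda+c|\lambda|$ is the support function of the $c$-neighborhood of the convex hull of the Weyl orbit of $2g\rho$. Here $\rho$ is half the sum of the positive coroots. Every coherent complex has finite width, so Theorem~\ref{i:main} matches two exhaustive filtrations.
\item For $c=0$ the width condition is the one defining the quasi-BPS categories of P\u adurariu and Toda \cite{PT1}. It originates in \cite{SVdB} and is developed for general groups in \cite{BPT}. In the Dolbeault setting, \cite{PT2} conjectures that Langlands duality exchanges the Harder--Narasimhan and quasi-BPS decompositions. Theorem~\ref{i:main} is a Betti counterpart of that conjecture, at the level of filtrations.
\item For $\cD$-modules, McGerty and Nevins \cite{MN} constructed recollements along Kempf--Ness strata, including those of $\Higgs_G$. Their theorem is the model for ours. Its proof uses algebraic microlocalization, which is not available for Betti sheaves of infinite rank.
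\item Homological mirror symmetry for certain wild Hitchin systems on $\mathbb P^1$ is proved in \cite{BHOS,JY}.
\end{enumerate}
\end{rmk}

\begin{eg}($G=SL_2$)
Let $\alpha$ be the positive coroot, and $V_n$ the representation of $PGL_2$ of highest weight $n\alpha$. Since $\iota_*\cO$ is a Koszul complex on $\check{\mathfrak g}^*$, the width of $V_n\otimes\cO$ is $\max\{0,n-g+1\}\,|\alpha|$. Compare the nilpotent Higgs bundle $L\oplus L^{-1}$ whose field $L\to L^{-1}\otimes\omega_\Sigma$ has $2n$ zeros. Its invariant line subbundle has degree $n-g+1$, so it lies in $\Higgs_G^{\le c}$ exactly when $V_n\otimes\cO$ has width at most $c$.
\end{eg}

\subsection{Applications}
The following corollaries are proved in Section~\ref{ss:mainthm}.

\subsubsection{Genus one}
We first answer the question about elliptic curves.

\begin{cor}\label{c:one}
Let $\Sigma=E$, and let $j:\Bun_G^{\le c}\hookrightarrow\Bun_G$ be the open substack of bundles satisfying the inequalities above. Then $\LL_G\circ j_!$ identifies $\Sh_\N(\Bun_G^{\le c})$ with $\Ind(\Coh_{\check\N}(\Loc_{\check G})^{\le c})$. If $G$ is semisimple and simply-connected, then
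$$\lim_{J}\Sh_\N(G_J/G_J)\simeq\Sh_\N(G_E)\simeq\Ind\big(\Coh_{\check\N}(\Loc_{\check G})^{\le0}\big),$$
where the limit, over the faces of an alcove, is that of \cite{LN}.
\end{cor}

\subsubsection{Supports from the spectral side}
The position of the singular support of an automorphic sheaf can be read from its spectral counterpart.

\begin{cor}\label{c:supp}
Let $\cF\in\Sh_\N(\Bun_G)$.
\begin{enumerate}
\item $SS(\cF)$ is disjoint from $\Higgs_G^{\le c}$ if and only if $\Hom(\cA,\LL_G\cF)=0$ for all $\cA\in\Coh_{\check\N}(\Loc_{\check G})^{\le c}$.
\item If $\LL_G\cF$ is coherent of width at most $c$, then $\cF$ is extended by zero from any open $U\subset\Bun_G$ such that $\Higgs_G^{\le c}\subset T^*U$.
\end{enumerate}
\end{cor}

\subsubsection{Categorical Kirwan surjectivity}
The next statement applies, for instance, to quiver varieties. For hypertoric varieties, a result of this kind was proved by C\^ot\'e, Gammage and Hilburn \cite[Corollary 6.1.10]{CGH}.

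\begin{cor}\label{c:kirwan}
Let $V$ be a representation of a connected reductive group $H$, with moment map $\bm$ on $T^*V$, and let $\theta$ be any character of $H$. Let $\Lambda\subset\bm^{-1}(0)$ be a closed conic isotropic subvariety that is the preimage of a subset of the affine quotient. Then the restriction
$$\Sh_\Lambda(V/H)\to\muSh_\Lambda(\bm^{-1}(0)^{\theta\text{-}ss}/H)$$
has a fully faithful left adjoint.
\end{cor}

\subsection{Outline of the argument in an example}
Let $G=SL_2$. The unstable strata $S_d$, $d\ge1$, consist of Higgs bundles with an invariant line subbundle of degree $d$. Each is the attracting locus of a one-parameter group, whose fixed points are the split Higgs bundles.

Suppose $d$ is large. Then $S_d$ is the preimage of a stratum of $\Bun_G$, and one extends across it by $j_!$. This extension is characterized by the vanishing of the constant term in degree $d$.

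For small $d$, the stratum $S_d$ is not defined by a condition on the underlying bundle. However, near a split Higgs bundle, a contact transformation turns it into the preimage of a submanifold of a new base. We represent the given microsheaf by a conic sheaf on the complement of this submanifold, and extend that sheaf by zero. A formula for the hyperbolic localization of $\muhom$ shows that the result does not depend on choices, so the local extensions glue. The same formula shows that the constant term vanishes on the semistable locus of the Levi subgroup.

After doing this for all $d\ge1$, we obtain a sheaf whose constant terms vanish in positive degrees. Under $\LL_G$, degrees of constant terms become weights, and this vanishing becomes the bound on the width.

\section{Preliminaries on microsheaves}

Until Section~\ref{s:spec}, the coefficient ring $k$ is commutative of finite global dimension. We write $\Sh(X)$ for the $\infty$-category of complexes of sheaves, with no finiteness conditions. The results of \cite{KS} that we use hold in this generality; see \cite{RS,NS1}. A closed bound on singular support is preserved by limits and colimits.

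\subsection{Microsheaves}
For a real manifold $X$, let $\muSh$ be the sheaf of categories on $T^*X$ associated to $\Omega\mapsto\Sh(X)/\Sh_{T^*X\setminus\Omega}(X)$. Let $\muSh_\Lambda$ be the subsheaf of objects supported in $\Lambda$. We use the following facts from \cite[Chapters 6--7]{KS} and \cite{NS1}.
\begin{itemize}
\item[(M1)] $\muSh(T^*X)=\Sh(X)$. The sheaf of morphisms is $\muhom$, and the support of $\cF$ is the support of $\muhom(\cF,\cF)$.
\item[(M2)] If a function vanishes on the support of a microsheaf, then its Hamiltonian flow preserves the support.
\item[(M3)] For a submersion $X\to Y$, microsheaves supported in $X\times_YT^*Y$ form the pullback of the sheaf $\muSh$ on $T^*Y$. Similarly, $\cF\mapsto\cF\boxtimes k_{\{0\}}$ identifies microsheaves on $T^*X$ with microsheaves on $J^1X=T^*X\times\R\subset S^*(X\times\R)$ supported in $T^*X\times\{0\}$.
\item[(M4)] A contactomorphism between germs of cosphere bundles lifts to an equivalence of the sheaves $\muSh$.
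\end{itemize}
By (M3), microsheaves on the cotangent stack of a smooth stack are defined by descent \cite[\S4]{NS2}.

Sheaves of categories take values in a compactly generated $\infty$-category. So pullback, proper base change and open--closed gluing behave as for sheaves of spaces \cite[Chapter 7]{Lur}. Our topological spaces are locally compact, metrizable and finite-dimensional, so equivalences can be checked on stalks.

\begin{lem}\label{l:contr}
Let the multiplicative monoid $\R_{\ge0}$ act on a space $Y$, and put $Z=0\cdot Y$. For an $\R_{>0}$-equivariant sheaf $\cE$ of complexes or of categories, $\Gamma(Y,\cE)\simeq\Gamma(Z,\cE|_Z)$.
\end{lem}
\begin{proof}
Open neighborhoods $O$ of $Z$ stable under $[0,1]$ are cofinal. For these, the action map $\R_{>0}\times O\to Y$ is surjective with intervals as fibers, so $\Gamma(Y,\cE)\simeq\Gamma(O,\cE)$, as in \cite[\S3.7]{KS}.
\end{proof}

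\begin{lem}\label{l:const}
Let $\cG\in\Sh(X\times\R)$, let $\Omega\subset T^*X$ be open and conic, and let $I$ be an open interval. Suppose the $T^*\R$-momentum vanishes on $SS(\cG)\cap(\Omega\times T^*I)$. Then for $a<b$ in $I$, the sheaves $\pr_*(\cG\otimes k_{[a,b)})$ and $\pr_*(\cG\otimes k_{(a,b]})$ on $X$ have no singular support in $\Omega$.
\end{lem}
\begin{proof}
Let $b$ vary, and push $\cG\otimes k_{\{a\le s<b\}}$ forward along $s$ to $X\times I$. Every nonzero covector in $SS(k_{\{a\le s<b\}})$ has nonzero $ds$-component. By the estimates for tensor products and proper direct images, the momentum dual to $b$ vanishes on the singular support of the result over $\Omega$. By (M2), this part of the singular support is invariant under translation in $b$. It is empty for $b<a$, hence empty. Now restrict to a fixed $b$. The other case is symmetric.
\end{proof}

The next lemma is a form of the doubling construction of Guillermou \cite{Gu}, Nadler--Shende \cite[\S7]{NS1} and Kuo--Li \cite[\S4]{KL}. We prove the form we need in Appendix~\ref{a:double}.

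\begin{lem}\label{l:double}
Let $\cF$ be a microsheaf on an open set $O\subset S^*X$, whose support $\Lambda$ is contained in a subanalytic isotropic set. Let $f\ge0$ be a contact Hamiltonian with compact support $D\subset O$ and flow $\psi_s$. For all small $s>0$, there is a sheaf on $X$ whose singular support at infinity lies in $D\cap(\Lambda\cup\psi_s\Lambda)$, and which is isomorphic to $\cF$ on $\operatorname{Int}(D)\setminus\psi_s\Lambda$.
\end{lem}

\subsection{Hyperbolic localization}\label{ss:hyp}
Let $X=V_+\times V_-\times X_0$ be a product of real vector spaces. Let $\R_{>0}$ act diagonally, with positive weights on $V_+$, negative weights on $V_-$, and trivially on $X_0$. In this paper a sheaf on $X$ is \emph{conic} if it is locally constant along the orbits of this action. It is then equivariant.

Let $p$ be the inclusion of the attracting locus $V_+\times X_0$, and $q$ its projection to $X_0$. For conic $\cF$, put
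$$h^*\cF=q_!p^*\cF,\qquad h^!\cF=q_*p^!\cF\simeq(p^!\cF)|_{X_0}.$$
We recall Braden's theorem \cite{Br} in this setting.

\begin{lem}\label{l:braden}
The functor $h^!$ is isomorphic to the functor $h^*$ for the inverse action.
\end{lem}
\begin{proof}
Let $B_\pm\subset V_\pm$ be the open unit balls, and $\pi:X\to X_0$ the projection. The orbits cut $(\overline B_+\setminus0)\times B_-$ into half-open intervals. Hence $\pi_!(\cF\otimes k_{\overline B_+\times B_-})$ computes $h^*$ for the inverse action. Dually, $\pi_*\sHom(k_{B_+\times\overline B_-},\cF)$ computes $h^!$. The moment map of the action vanishes on $SS(\cF)$, and is positive on the nonzero covectors of $SS(k_{B_+\times\overline B_-})$. So the two sheaves being pushed forward are isomorphic \cite[Proposition 5.4.14]{KS}.
\end{proof}

The induced action on $T^*X$ is of the same kind, with fixed locus $T^*X_0$. The following is a microlocal analogue of the commutation of hyperbolic localization with nearby cycles \cite{Ri}.

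\begin{prop}\label{p:hyp}
For conic sheaves $\cF,\cG$, there is an isomorphism, up to shift,
$$h^!\muhom(\cF,\cG)\simeq\muhom(h^*\cF,h^!\cG).$$
\end{prop}
\begin{proof}
The sheaf $\muhom(\cF,\cG)$ is the Fourier--Sato transform of the specialization, along the diagonal, of the kernel $\sHom(\pr_2^*\cF,\pr_1^!\cG)$. We show that $h^!$ commutes with each of these three operations.

First, by adjunction and base change, $h^!$ for the diagonal action takes the kernel to $\sHom(\pr_2^*h^*\cF,\pr_1^!h^!\cG)$.

Second, specialization is obtained by pulling back along $(x,w,s)\mapsto(x,x-sw)$ for $s>0$, applying $*$-extension to $s\in\R$, and $*$-restricting to $s=0$. The group acts trivially on $s$. The functor $h^!=q_*p^!$ commutes with the first two steps. It commutes with the last by Lemma~\ref{l:braden}.

Third, the Fourier--Sato transform commutes with $p^!$ and $q_*$ in the base directions \cite[Proposition 3.7.13]{KS}. In a cotangent fiber, $h^!$ is $!$-restriction to the annihilator of $V_+$, followed by $*$-pushforward along $V_-^*$. By \cite[Proposition 3.7.14]{KS}, these correspond up to shift to $*$-pushforward along $V_+$, followed by $!$-restriction to the zero of $V_-$. By base change, this is $h^!$ in the tangent fiber.
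\end{proof}

\section{Extension across a Kempf--Ness stratum}

\subsection{The linear model}
Let $X=V\times V_0\times\R$, with the flow $\varphi_s=e^{sA}$ on $V$, where $A$ is diagonal and positive. This is the setting of Section~\ref{ss:hyp} with $V_-=V$, $V_+=0$, and group element $e^{-s}$. So $h^*$ is restriction to $\{v=0\}$.

Write points of $J=J^1(V\times V_0)\subset S^*X$ as $(v,\xi,y)$, with $y\in J^1V_0$. The flow is $(e^{sA}v,e^{-sA}\xi,y)$, with Hamiltonian $m=\langle Av,\xi\rangle$. Its attracting locus is $J^+=\{v=0\}$. Let $\tau_s$ be the Reeb flow, which translates the last coordinate of $X$. Call a closed subset of an open subset of $J$ \emph{admissible} if it is subanalytic and isotropic, lies in $\{m=0\}$, and meets each Reeb line at most once.

\begin{prop}\label{p:model}
Let $O$ be a neighborhood of $z=(0,0,y_0)$, and let $\Lambda\subset O$ be admissible.
\begin{enumerate}
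\item Every $\cG\in\muSh_\Lambda(O)$ is isomorphic near $z$ to a conic sheaf.
\item For every $\cF^\circ\in\muSh_\Lambda(O\setminus J^+)$, there are a neighborhood $O'$ of $z$ and a conic sheaf $\cF$ with $h^*\cF=0$, such that $\cF\simeq\cF^\circ$ on $O'\setminus J^+$. Moreover, if $(0,\xi,y)\in O'$ lies in $SS(\cF)$, then $(0,0,y)\in\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $z\in\Lambda$ and $O=\{|v|<3\epsilon,\ |\xi|<\delta\}\times O_0$. This box meets each orbit in an interval. Put $K=\{|v|\le2\epsilon,\ \xi=0,\ y=y_0\}$. By (M2), the support of the given microsheaf is invariant under the flow, and the backward flow contracts $K$ to $z$. If $\tau_{-s}K$ met the support, then $\tau_{-s}z$ would lie in $\Lambda$. Therefore, for small $s>0$,
\begin{equation}\label{e:gap}
\text{the $\tau_s$-translate of the support is disjoint from $K$.}
\end{equation}

(1) Choose a Riemannian metric on $V$ that is invariant under the flow over the shell $\epsilon<|v|<2\epsilon$. Take a product of bump functions of $|v|$, of the length of $\xi$ in this metric, and of $y$. This gives a Hamiltonian $f\ge0$ that is compactly supported in $O$, equal to $1$ near $K$, and invariant over the shell. Let $\cG'$ be the sheaf given by Lemma~\ref{l:double}. By \eqref{e:gap}, $\cG'\simeq\cG$ near $K$.

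The flow of $f$ preserves $\{m=0\}$ over the shell. So over a thinner shell, $SS(\cG')\subset\{m=0\}$, and $\cG'$ is constant along orbits. Replace $\cG'$ beyond this shell by its conic extension. There is now a neighborhood $B$ of $z$ such that $m$ vanishes on $SS(\cG')\cap\varphi_s(B)$ for all $s>-1$.

Let $\widetilde\cG$ be the pullback of $\cG'$ under the action map $X\times\R\to X$. It satisfies the hypothesis of Lemma~\ref{l:const} over $B$, with $I=(-1,\infty)$. Put $\cG_b=\pr_*(\widetilde\cG\otimes k_{[b,\infty)})$, and consider the maps
$$\cG'\longleftarrow\cG_0\longrightarrow\cG_\infty:=\colim_{b\to\infty}\cG_b.$$
Their fibers are $\lim_b\pr_*(\widetilde\cG\otimes k_{(0,b]})$ and $\colim_b\pr_*(\widetilde\cG\otimes k_{[0,b)})$. So both maps are isomorphisms over $B$. Locally on $\{v\ne0\}$, the sheaves $\cG_b$ stabilize to the conic sheaf that agrees with $\cG'$ beyond the shell. The points with $v=0$ are fixed, so $\cG_\infty$ is conic.

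(2) Let $\bS$ be the sphere $|v|=\epsilon$, and write $v=\varphi_r(\theta)$ with $\theta\in\bS$. The momentum dual to $r$ is $m$. The momentum $\eta$ dual to $\theta$ satisfies $|\eta|\le C|\xi|$ for $r\le0$, with $C$ a constant. By (M3), $\cF^\circ$ is pulled back from a microsheaf on an open subset of $J^1(\bS\times V_0)$. This open subset contains $K_y=\bS\times\{\eta=0\}\times\{y\}$ for all $y\in O_0$. By Lemma~\ref{l:double} and \eqref{e:gap}, that microsheaf is represented near $K_{y_0}$ by a sheaf $\cF'$.

Let $\cF$ be the extension by zero of $\cF'\boxtimes k_\R$ across $\{v=0\}$, where $\R$ is the $r$-line. If $O'$ is small, then $O'\setminus J^+$ projects into a small neighborhood of $K_{y_0}$. So $\cF\simeq\cF^\circ$ there.

Finally, suppose that $y$ is near $y_0$ and $(0,0,y)\notin\Lambda$. By invariance of the support, $SS(\cF')$ misses $K_y$. By the bound on $\eta$, the singular supports of the sheaves $\cF'\boxtimes k_{(b,\infty)}$, extended by zero, miss a neighborhood of $(0,\xi,y)$ that is independent of $b$. The same then holds for their colimit $\cF$ as $b\to-\infty$.
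\end{proof}

\subsection{Kempf--Ness strata}
Let a connected reductive group $H$ act on a smooth quasi-projective complex variety $R$, with moment map $\bm$ on $T^*R$. Let $\cU\subset\bm^{-1}(0)$ be an invariant Zariski open subset, so that $\cU/H$ is open in $T^*(R/H)$.

Let $\lambda:\C^*\to H$ be a homomorphism. Write $L$ for its centralizer, $Q$ for its parabolic of non-negative weights, and $U^-$ for the opposite unipotent radical. Let $Z$ be a union of connected components of $\cU^\lambda$, and let $\pi:Z^+\to Z$, $\pi(w)=\lim_{t\to0}\lambda(t)w$, be its attracting scheme in $\cU$.

\begin{defn}
If $H\times^QZ^+\to\cU$ is a closed embedding, we call its image $S$ a \emph{Kempf--Ness stratum} with \emph{center} $Z$. A closed invariant subset $\Lambda\subset\cU$ is \emph{saturated} if $\Lambda\cap Z^+=\pi^{-1}(\Lambda\cap Z)$.
\end{defn}

Let $m_\lambda$ be the real moment map of $\lambda(\R_{>0})$. For $z\in Z$, let $i_+$ denote the inclusion of the germ at $z$ of the attracting manifold of $\lambda$ in $T^*R$.

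\begin{defn}
A microsheaf $\cF$ defined near $z\in Z$ is \emph{clean at $z$} if $(i_+^!\muhom(\cF,\cG))_z=0$ for every germ $\cG$ at $z$ supported in a conic subanalytic isotropic subset of $\{m_\lambda=0\}$.
\end{defn}

\begin{thm}\label{t:ext}
Let $S\subset\cU$ be a Kempf--Ness stratum, and let $\Lambda\subset\cU$ be a saturated conic isotropic subvariety. Every $\cF^\circ\in\muSh_\Lambda((\cU\setminus S)/H)$ extends to an object $\cF\in\muSh_\Lambda(\cU/H)$ that is clean at every point of $Z$. For every $\cG\in\muSh_\Lambda(\cU/H)$, restriction is an isomorphism
$$\Hom(\cF,\cG)\xrightarrow{\ \sim\ }\Hom(\cF^\circ,\cG|_{\cU\setminus S}).$$
Thus restriction to $\cU\setminus S$ has a fully faithful left adjoint.
\end{thm}

We first prove this for germs. Write $j:\Lambda\setminus S\to\Lambda$ for the inclusion.

\begin{lem}\label{l:local}
Let $z\in Z\cap\Lambda$.
\begin{enumerate}
\item Let $\cF,\cG$ be germs at $z$ supported in $\Lambda$, with $\cF$ clean at $z$. Then $\muhom(\cF,\cG)_z\simeq(j_*j^*\muhom(\cF,\cG))_z$.
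\item Let $O\subset T^*R$ be a neighborhood of $z$. After shrinking $O$, any object of $\muSh_\Lambda(O\setminus S)$ extends to an object of $\muSh_\Lambda(O)$ that is clean at every point of $O\cap Z$.
\end{enumerate}
\end{lem}
\begin{proof}
The stabilizer of $z$ lies in $Q$, so $U^-$ acts locally freely at $z$. Near $z$, the zero set of the moment map of $U^-$ is therefore a $\lambda$-invariant coisotropic submanifold, whose leaves are the $U^-$-orbits. The Darboux theorem for coisotropic submanifolds holds equivariantly for the compact group $\lambda(S^1)$, by Moser's argument. It gives holomorphic symplectic coordinates
$$(v',a,x_0;\ \xi',b,\xi_0)$$
centered at $z$, in which this submanifold is $\{b=0\}$ and $\lambda$ acts diagonally. The coordinates $a$ run along $U^-$-orbits, so they have negative weights. We choose the remaining polarization so that $v'$ has negative weights and $x_0$ has weight zero.

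The attracting manifold is $\{v'=0,\ a=0\}$. Near $z$, the stratum is swept out from $Z^+$ by a neighborhood of $1\in U^-$. Hence
$$S=\bm^{-1}(0)\cap\{v'=0\}\quad\text{near }z.$$

Pass to $J^1R$ by (M3). The coordinate change lifts to a strict contactomorphism onto a germ of the space $J$ above, where $V$ has coordinates $(v',a)$. It takes $m_\lambda$ to $m$, up to sign, and intertwines the flows. Transport microsheaves by (M4). A conic subanalytic isotropic subset of $\{m_\lambda=0\}$ becomes admissible, since it lies in $T^*R\times\{0\}$. Since $\Lambda\subset\{b=0\}$, (M3) shows that microsheaves supported in $\Lambda$ are pulled back along the projection forgetting $a$.

(1) The sheaf $\muhom(\cF,\cG)$ is locally constant in $a$. So at $z$, its $!$-restrictions to $\{v'=0\}$ and to $\{v'=0,\ a=0\}$ agree up to shift. The second vanishes by cleanness. The first is the fiber of the map in question.

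(2) Apply Proposition~\ref{p:model}(2) on the space without the coordinates $a,b$, and pull back. This gives an extension $\cF$ represented by a conic sheaf with $h^*\cF=0$. By Proposition~\ref{p:model}(1), any test germ $\cG$ at a nearby point of $Z$ is represented by a conic sheaf. Proposition~\ref{p:hyp} then gives $h^!\muhom(\cF,\cG)=0$. So $\cF$ is clean.

It remains to check that $\cF$ is supported in $\Lambda$. By Proposition~\ref{p:model}(2) and $U^-$-invariance, it suffices to treat a point $w$ near $z$ with $v'=a=b=0$ whose limit under $\lambda$ lies in $\Lambda$. Let $x\in\operatorname{Lie}H$ have weight $n$, so that
$$\langle\bm(\lambda(t)w),x\rangle=t^{-n}\langle\bm(w),x\rangle.$$
For $n\ge0$, letting $t\to0$ gives $\langle\bm(w),x\rangle=0$. For $n<0$, the same holds because $b=0$. Thus $w\in Z^+$, and $w\in\Lambda$ by saturation. The last coordinate of $w$ in $J^1R$ is zero, as the flow preserves it.
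\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Theorem~\ref{t:ext}]
Let $\cC$ be the equivariant sheaf of categories $\muSh_\Lambda$ on $\Lambda$, and put $\cD=j_*j^*\cC$. In this proof, $S$, $Z^+$ and $Z$ stand for their intersections with $\Lambda$. Open--closed gluing gives
$$\Gamma(\Lambda/H,\cC)\simeq\Gamma(\Lambda/H,\cD)\times_{\Gamma(S/H,\cD|_S)}\Gamma(S/H,\cC|_S).$$
We have $S/H=Z^+/Q$. Apply Lemma~\ref{l:contr} to each term $Q^n\times Z^+$ of its nerve, with $\lambda$ acting on $Q$ by conjugation. This replaces $Z^+/Q$ by $Z/L$:
\begin{equation}\label{e:glue}
\muSh_\Lambda(\cU/H)\simeq\muSh_\Lambda((\cU\setminus S)/H)\times_{\Gamma(Z/L,\cD|_Z)}\Gamma(Z/L,\cC|_Z).
\end{equation}
Let $\cC^{cl}\subset\cC|_Z$ be the full subsheaf of objects that are clean at every point. It is $L$-invariant, since its definition involves only $\lambda$. By Lemma~\ref{l:local}, the functor $\cC^{cl}\to\cD|_Z$ is an equivalence on stalks, hence on sections over $Z/L$. By \eqref{e:glue}, this produces the clean extension. The statement about morphisms follows from \eqref{e:glue} and Lemma~\ref{l:local}(1).
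\end{proof}

\section{Higgs bundles}

All statements in this section can be proved one connected component of $\Bun_G$ at a time, so we fix one.

\subsection{Harder--Narasimhan strata}
We use the following standard facts \cite{DP,HZ,HL}.
\begin{itemize}
\item[(H1)] An unstable Higgs bundle has a unique reduction to a parabolic $P_\gamma$ that has slope $\gamma\neq0$ and semistable Levi quotient. The \emph{type} $\gamma\in\fa$ is well defined up to the Weyl group. The loci $S_\gamma$ of fixed type form a $\Theta$-stratification. The center of $S_\gamma$ is the stack of semistable $M_\gamma$-Higgs bundles of slope $\gamma$.
\item[(H2)] $\Higgs_G^{\le c}$ is quasi-compact. It is the union of $\Higgs_G^{ss}$ and the finitely many $S_\gamma$ with $|\gamma|\le c$. Those with $|\gamma|=c$ are closed in it.
\item[(H3)] The numbers $(\lambda,\nu)/|\lambda|$ are bounded above over all reductions of the bundles in a quasi-compact open $U\subset\Bun_G$. The set of all slopes is discrete.
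\end{itemize}
Order the strata by increasing $|\gamma|$, so that the union of each initial segment with $\Higgs_G^{ss}$ is open.

Every quasi-compact open $U\subset\Bun_G$ has the form $R/H$, with $H=GL_N$ and $R$ smooth and quasi-projective. If $T^*U$ contains an initial segment, then its last member is a Kempf--Ness stratum in it. This is the description of $\Theta$-strata of quotient stacks in \cite{HL}. The cone $\N$ is Lagrangian \cite{Gi}. It is saturated, since a $P_\gamma$-Higgs bundle is nilpotent exactly when its Levi quotient is.

The same description computes constant terms, as in \cite{DG}. The open substack of $\Bun_{M_\lambda}$ lying over $U$ is a union of quotients $R^0/L$, where $R^0$ is a component of the fixed locus of a one-parameter subgroup of $H$. Its preimage in $\Bun_{P_\lambda}$ is $R^+/Q$, where $R^+$ is the attracting locus. Linearize the action near a point of $R^0$. Then, up to shift, $\CT_{\lambda,!}$ and $\CT_{\lambda,*}$ become the functors $h^*$ and $h^!$. In particular, by Lemma~\ref{l:braden},
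\begin{equation}\label{e:opp}
\CT^\nu_{\lambda,*}\cF=0\quad\Longleftrightarrow\quad\CT^\nu_{-\lambda,!}\cF=0.
\end{equation}
For a type $\gamma$, abbreviate $\CT^\gamma_{\gamma,!}$ and $\CT^\gamma_{\gamma,*}$ to $\CT^\gamma_!$ and $\CT^\gamma_*$.

\begin{lem}\label{l:ct}
Let $i$ be the inclusion of $S_\gamma$, and let $z$ be a point of its center.
\begin{enumerate}
\item For any sheaves $\cF,\cG$ on $\Bun_G$, we have, up to shift,
$$(i^!\muhom(\cF,\cG))_z\simeq\muhom(\CT^\gamma_!\cF,\CT^\gamma_*\cG)_z.$$
\item If $\cF\in\Sh_\N(\Bun_G)$ is clean at $z$, then $z\notin SS(\CT^\gamma_!\cF)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) On a chart, $\muhom(\cF,\cG)$ is $H$-equivariant and $S_\gamma=H\times^QZ^+$. So its $!$-restrictions to $S_\gamma$ and to $Z^+$ agree at $z$ up to shift. Apply Proposition~\ref{p:hyp}.

(2) Let $\cG$ be the pushforward of $h^*\cF$ along $R^0\to R$. Then $h^!\cG=h^*\cF$, so Proposition~\ref{p:hyp} gives $h^!\muhom(\cF,\cG)\simeq\muhom(h^*\cF,h^*\cF)$ up to shift. By (M1), it follows that $SS(h^*\cF)\subset\N\cap T^*R^0$. Therefore $\cG$ is an allowed test object in the definition of cleanness. So $\muhom(h^*\cF,h^*\cF)_z=0$, and (M1) applies again.
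\end{proof}

\subsection{Constant terms}
For $\cF\in\Sh_\N(\Bun_G)$, consider the condition
\begin{equation}\label{e:star}
SS(\CT^\gamma_!\cF)\cap\Higgs^{ss}_{M_\gamma}=\emptyset\quad\text{for all types $\gamma$ with }|\gamma|>c.
\end{equation}

\begin{prop}\label{p:star}
Suppose $\cF$ satisfies \eqref{e:star}.
\begin{enumerate}
\item For every sheaf $\cG$ on $\Bun_G$, $\Hom(\cF,\cG)\simeq\Gamma(\Higgs_G^{\le c},\muhom(\cF,\cG))$.
\item $\cF$ is extended by zero from any open $U$ with $\Higgs_G^{\le c}\subset T^*U$.
\item $\cF\in\cW^{\le c}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $|\gamma|>c$. By Lemma~\ref{l:ct}(1), the sheaf $i^!\muhom(\cF,\cG)$ vanishes on the center of $S_\gamma$. By Lemma~\ref{l:contr}, it has no sections over $S_\gamma$. So adding these strata one at a time does not change the sections of $\muhom(\cF,\cG)$. The limit is $\Hom(\cF,\cG)$, by (M1).

(2) Let $i$ be the inclusion of the complement of $U$. Taking $\cG=i_*i^*\cF$ in (1) gives $i^*\cF=0$.

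(3) We use an argument in the style of Kempf. We first observe:
\begin{equation}\label{e:proj}
\text{if $\CT^\nu_{\lambda,!}\cF\ne0$ and $(\lambda,\nu)>0$, then $\CT^\gamma_!\cF\ne0$ for some $\gamma$ with $|\gamma|\ge(\lambda,\nu)/|\lambda|$.}
\end{equation}
Indeed, let $\gamma$ be the point nearest to $\nu$ in the closed cone $\{\lambda'\in\fa:P_{\lambda'}\supset P_\lambda\}$. Then $|\gamma|\ge(\lambda,\nu)/|\lambda|$. Also $\gamma$ is the orthogonal projection of $\nu$ to the span of the face containing $\gamma$ in its relative interior. So it is the slope of the induced $M_\gamma$-bundle. By transitivity of constant terms, $\CT^\nu_{\lambda,!}$ factors through $\CT^\gamma_!$. This proves \eqref{e:proj}.

Suppose $\cF\notin\cW^{\le c}$. Then $\cF'=\CT^\gamma_!\cF\ne0$ for some $\gamma$ with $|\gamma|>c$. By (2), (H2) and (H3), we may take $|\gamma|$ maximal. By \eqref{e:star}, $SS(\cF')$ contains only unstable $M_\gamma$-Higgs bundles. Take the first stratum of $\Higgs_{M_\gamma}$ that it meets. This stratum has slope $\gamma+\delta$, where $\delta\ne0$ lies in the span of the coroots of $M_\gamma$, so that $(\gamma,\delta)=0$.

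Since $SS(\cF')$ is closed, it contains a point $z$ of the center of this stratum. Near $z$, the sheaf $\muhom(\cF',\cF')$ is supported on the stratum, and its stalk at $z$ is nonzero. By Lemma~\ref{l:ct}(1) for $M_\gamma$, the corresponding constant term of $\cF'$ is nonzero. By transitivity, $\CT^{\gamma+\delta}_{\gamma+\epsilon\delta,!}\cF\ne0$ for small rational $\epsilon>0$. But for such $\epsilon$,
$$\frac{(\gamma+\epsilon\delta,\gamma+\delta)}{|\gamma+\epsilon\delta|}=\frac{|\gamma|^2+\epsilon|\delta|^2}{\sqrt{|\gamma|^2+\epsilon^2|\delta|^2}}>|\gamma|.$$
By \eqref{e:proj}, this contradicts the maximality of $|\gamma|$.
\end{proof}

\begin{thm}\label{t:aut}
The restriction functor $r:\Sh_\N(\Bun_G)\to\muSh_\N(\Higgs_G^{\le c})$ has a fully faithful left adjoint $e$, with image $\cW^{\le c}$. The category $\cW^{\le c}$ is generated by objects that are compact in $\Sh_\N(\Bun_G)$.
\end{thm}
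\begin{proof}
Objects of $\cW^{\le c}$ satisfy \eqref{e:star}. By Proposition~\ref{p:star}(1), $\Hom(\cF,\cG)\simeq\Hom(r\cF,r\cG)$ for $\cF\in\cW^{\le c}$ and every $\cG$.

Given a microsheaf on $\Higgs_G^{\le c}$, extend it across the remaining strata in order, using Theorem~\ref{t:ext}. By (M1), the result is an object of $\Sh_\N(\Bun_G)$. It satisfies \eqref{e:star} by Lemma~\ref{l:ct}(2), so it lies in $\cW^{\le c}$ by Proposition~\ref{p:star}(3). This proves the first assertion. It follows that $\cW^{\le c}$ is the left orthogonal of $\ker r$.

At a smooth point of $\N$ on a chart, the microstalk functor on $\Sh_\N(\Bun_G)$ preserves limits and colimits. So it is corepresented by a compact object \cite[\S4]{GPS}. For points in $\Higgs_G^{\le c}$, these objects are left orthogonal to $\ker r$, and their common right orthogonal is $\ker r$. Hence they generate $\cW^{\le c}$.
\end{proof}

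\section{Local systems}\label{s:spec}

From now on $k=\C$. We fix a square root of $\omega_\Sigma$, which removes the half-twist used in \cite{GLC1}.

\subsection{Weights of spectral constant terms}
For the diagram $\Loc_{\check G}\xleftarrow{p}\Loc_{\check P_\lambda}\xrightarrow{q}\Loc_{\check M_\lambda}$, put $\CT^\spec_\lambda=q_*p^!$. Since $\lambda$ is central in $\check M_\lambda$, sheaves on $\Loc_{\check M_\lambda}$ are graded by $\lambda$-weights. For coherent $\cA$, the object $\CT^\spec_\lambda\cA$ is bounded below. So the vanishing of a weight component can be tested in $\QCoh$, and is not affected by projecting to $\IndCoh_{\check\N}$.

\begin{lem}\label{l:weight}
Let $\cA$ be coherent, and let $w$ be the largest $\lambda$-weight in the derived fibers of $\iota_*\cA$ along $\check M_\lambda^{2g}$. Then the largest $\lambda$-weight of $\CT^\spec_\lambda\cA$ is $w-(2g-1)n_\lambda$. If those fibers all vanish, so does $\CT^\spec_\lambda\cA$.
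\end{lem}
\begin{proof}
Drop $\lambda$ from the notation for groups. Put $\cY_G=\check G^{2g}/\check G$, and similarly $\cY_P$ and $\cY_M$, with maps $\cY_G\xleftarrow{p'}\cY_P\xrightarrow{q'}\cY_M$. We may compute weights after pushing forward to $\cY_M$.

The complex $\cE=p'^!\iota_*\cA$ is perfect. The relative tangent complex of $p'$ has class $-(2g-1)[\check{\mathfrak g}/\check{\mathfrak p}]$, so the relative dualizing line has weight $-(2g-1)n_\lambda$. Hence the largest weight of $\cE|_{\cY_M}$ is $w-(2g-1)n_\lambda$.

Functions on $\check P^{2g}$ have non-positive weights, with weight zero part $\cO(\check M^{2g})$. The Chevalley--Eilenberg complex of the unipotent radical has negative weights in positive degrees. By the graded Nakayama lemma, for any perfect complex on $\cY_P$, its pushforward to $\cY_M$ and its restriction to $\cY_M$ have the same largest weight.

Finally, the map $\Loc_{\check P}\to\Loc_{\check G}\times_{\cY_G}\cY_P$ is a base change of the closed embedding $\{1\}/\check P\to(\check P\times_{\check G}\{1\})/\check P$. The structure sheaf of this derived fiber product is an exterior algebra on $(\check{\mathfrak g}/\check{\mathfrak p})^*$. By the Koszul resolution and base change, the pushforward of $p^!\cA$ to $\cY_P$ has a filtration with graded pieces
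$$\cE\otimes\Sym^n(\check{\mathfrak g}/\check{\mathfrak p})[-2n],\qquad n\ge0.$$
It converges in each cohomological degree. Since $\check{\mathfrak g}/\check{\mathfrak p}$ has negative weights, only $n=0$ contributes to the largest weight.
\end{proof}

In particular, the width of a complex does not depend on the presentation of $\pi_1(\Sigma)$.

\subsection{The Langlands equivalence}
Let $\mathsf R=H^0(\Loc_{\check G},\cO)$, a finitely generated algebra. We use the following results.

\begin{thm}[\cite{GLC1,GLC3,GLC5}]\label{t:glc}
\begin{enumerate}
\item $\LL_G$ is a $\QCoh(\Loc_{\check G})$-linear equivalence. The compact objects of its target form $\Coh_{\check\N}(\Loc_{\check G})$.
\item Objects supported over closed points of $\operatorname{Spec}\mathsf R$ correspond to ind-constructible sheaves. On these, $\LL_G$ agrees with the de Rham Langlands equivalence under the Riemann--Hilbert correspondence.
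\item Up to shift, the de Rham equivalences for $G$ and $M_\lambda$ intertwine $\CT^\spec_\lambda$ with $\CT_{\lambda,*}$ translated by the bundle $\rho_{P_\lambda}(\omega_\Sigma)$.
\end{enumerate}
\end{thm}

Part (2) is the comparison of the restricted equivalences in \cite[\S0.3, \S3]{GLC1}, and (3) is the compatibility with constant terms proved in \cite{GLC3}.

The equivalence for $M_\lambda$ matches degrees of bundles with central characters. The translation changes $(\lambda,\nu)$ by $(g-1)n_\lambda$. So for ind-constructible $\cF\in\Sh_\N(\Bun_G)$ and any $d$, parts (2) and (3) give
\begin{equation}\label{e:dict}
\begin{gathered}
\CT^\nu_{\lambda,*}\cF=0\ \text{ for all $\nu$ with }(\lambda,\nu)=d\\
\Longleftrightarrow\quad\CT^\spec_\lambda\LL_G\cF\ \text{ vanishes in weight }-d-(g-1)n_\lambda.
\end{gathered}
\end{equation}
The other common normalization of $\LL_G$ differs by the Chevalley involution, which preserves widths. As a check on the signs, the constant terms $\CT_{\lambda,*}$ of the Whittaker object begin at $d=(g-1)n_\lambda$. By Lemma~\ref{l:weight}, the largest weight of $\CT^\spec_\lambda\cO$ is $-(2g-2)n_\lambda$, as \eqref{e:dict} requires.

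\begin{lem}\label{l:nak}
The equivalence \eqref{e:dict} holds for every compact $\cF\in\Sh_\N(\Bun_G)$.
\end{lem}
\begin{proof}
For a maximal ideal $\mathfrak m\subset\mathsf R$, let $\cF/\mathfrak m$ be the tensor product of $\cF$ with the Koszul complex on generators of $\mathfrak m$. By Theorem~\ref{t:glc}(2), it is ind-constructible.

If $\cF'$ is compact, each $H^n\Hom(\cF',\cF)$ is a finitely generated $\mathsf R$-module, since this holds for coherent complexes on $\Loc_{\check G}$. By Nakayama's lemma, $\Hom(\cF',\cF)=0$ if and only if $\Hom(\cF',\cF/\mathfrak m)=0$ for all $\mathfrak m$. It therefore suffices to show that each side of \eqref{e:dict} says that $\cF$ is right orthogonal to a family of compact objects.

For the spectral side, take the objects $p_*q^*\cA$, where $\cA\in\Coh_{\check\N}(\Loc_{\check M_\lambda})$ has the given weight. They lie in $\Coh_{\check\N}(\Loc_{\check G})$ by \cite[\S13]{AG}.

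For the automorphic side, note that on a chart all objects of $\Sh_\N(\Bun_G)$ are weakly constructible for one stratification. A stalk of $\CT_{\lambda,*}\cF$ is the fiber of $\Gamma(B,\cF)\to\Gamma(B\setminus R^+,\cF)$, for a small ball $B$ independent of $\cF$. This functor preserves limits and colimits, so it is corepresented by a compact object.
\end{proof}

\subsection{The main theorem}\label{ss:mainthm}

\begin{thm}\label{t:main}
The functor $\LL_G\circ e$ is an equivalence
$$\muSh_\N(\Higgs_G^{\le c})\xrightarrow{\ \sim\ }\Ind\big(\Coh_{\check\N}(\Loc_{\check G})^{\le c}\big).$$
\end{thm}
\begin{proof}
By Theorem~\ref{t:aut}, the source is the ind-completion of the category of compact objects of $\Sh_\N(\Bun_G)$ that lie in $\cW^{\le c}$. For compact $\cF$, we have
\begin{align*}
\cF\in\cW^{\le c}
&\iff\CT^\nu_{\lambda,*}\cF=0\text{ whenever }(\lambda,\nu)<-c|\lambda|&&\text{by \eqref{e:opp}}\\
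&\iff\CT^\spec_\lambda\LL_G\cF\text{ has weights}\le c|\lambda|-(g-1)n_\lambda\text{ for all }\lambda&&\text{by Lemma~\ref{l:nak}}\\
&\iff\LL_G\cF\text{ has width at most }c&&\text{by Lemma~\ref{l:weight}.}\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:one}]
Let $P$ be the Harder--Narasimhan parabolic of a bundle on $E$. The bundle associated to $\mathfrak g/\mathfrak p$ has only negative slopes, so it has no sections. Thus every Higgs field preserves the reduction, and $\Higgs_G^{\le c}=T^*\Bun_G^{\le c}$. By (M1) and Proposition~\ref{p:star}(2), the functor $e$ is $j_!$. The description of $\Sh_\N(G_E)$ as a limit is the main theorem of \cite{LN}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:supp}]
Part (1) holds because $\ker r$ is the right orthogonal of the image of $e$. Part (2) follows from Theorem~\ref{t:main} and Proposition~\ref{p:star}(2).
\end{proof}

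\begin{proof}[Proof of Corollary~\ref{c:kirwan}]
The $\theta$-unstable locus of $\bm^{-1}(0)$ is a finite union of Kempf--Ness strata, which can be added one at a time. A point and its limit have the same image in the affine quotient, so $\Lambda$ is saturated. Apply Theorem~\ref{t:ext} to each stratum.
\end{proof}

\section{Remarks}

\subsection{The role of the group action}
Theorem~\ref{t:ext} fails for general closed subsets. Let $\Lambda=\{x\xi=0\}\subset T^*\C$, and remove the origin. A microsheaf on what remains is a pair of local systems on punctured lines. For a pair that extends, the two monodromies have the same eigenvalues away from $1$. So not every pair extends.

\subsection{Structure of the A-model}
Theorem~\ref{t:main} shows that $\muSh_\N(\Higgs_G^{ss})$ depends, up to equivalence, only on the genus of $\Sigma$; compare \cite{NS2}. It also shows that this category is linear over the ring $\mathsf R$ of functions on the dual character variety, with finitely generated Ext groups between compact objects.

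\subsection{Scope}
Theorems~\ref{t:ext} and \ref{t:aut} do not use the Langlands correspondence. Characteristic zero enters only in Section~\ref{s:spec}. We do not compare $\LL_G\circ j_!$ with the functor that \cite{LN} builds from Hecke categories. We also make no claim about Floer theory on singular moduli spaces.

\appendix

\section{Doubling}\label{a:double}

\begin{proof}[Proof of Lemma~\ref{l:double}]
Let $n=\dim X$, and let $\pi:S^*X\to X$ be the projection.

We first arrange that $\pi|_\Lambda$ has finite fibers near $D$. The configurations of $n+1$ distinct points of $\Lambda$ are covered by countably many manifolds of dimension at most $n^2-1$. The condition that they lie in one fiber of $\pi$ has codimension $n^2$. Contact vector fields take arbitrary values at finitely many distinct points. So by the Sard and Baire theorems, after a generic small compactly supported contact isotopy, each fiber contains at most $n$ points of $\Lambda$ near $D$. This isotopy acts on sheaves and microsheaves by \cite{GKS}, so we may conjugate by it.

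For $U\subset X$ open, let $\cP(U)$ be the category of sheaves on $U$ whose singular support lies in $\Lambda$ near $D$, modulo those whose singular support misses $D$. We claim that microlocalization
$$\cP\longrightarrow\pi_*(\muSh_\Lambda|_D)$$
is an equivalence on stalks. The stalk of the target at $x$ is the product of the stalks of $\muSh_\Lambda$ at the points $p_1,\dots,p_l$ of $\Lambda\cap D\cap\pi^{-1}(x)$.

The refined microlocal cut-off \cite[Proposition 5.2.3]{KS} has the following consequence. If a germ $\cG$ at $x$ has singular support in $\Lambda$ near $p_i$, then there is a map $\cG_i\to\cG$ that is an isomorphism at $p_i$, with $SS(\cG_i)\cap\pi^{-1}(x)\subset\{p_i\}$. This gives essential surjectivity, and shows that $\cG\simeq\bigoplus_i\cG_i$ in $\cP_x$. Morphisms out of $\cG_i$, in either category, are computed by a filtered colimit over replacements of $\cG_i$. In both cases, the replacements whose singular support over $x$ lies in $\{p_i\}$ are cofinal. The claim follows.

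By \cite{GKS}, the flow $\psi_s$ is quantized by functors $\Psi_s$, with continuation maps $\cG\to\Psi_s\cG$ for $s\ge0$. Let $w_s(\cG)$ be the fiber of the continuation map. It vanishes if $SS(\cG)$ misses $D$. By Lemma~\ref{l:const}, its singular support at infinity lies in $D$, hence in $D\cap(SS(\cG)\cup\psi_sSS(\cG))$. For $U'\Subset U$ and small $s$, the restriction $w_s(\cG)|_{U'}$ depends only on $\cG|_U$.

Thus $\cG\mapsto(w_s(\cG))_s$ defines a morphism from $\cP$ to the sheaf associated to
$$U\longmapsto\colim_{\epsilon\to0}\prod_{0<s<\epsilon}\Sh(U).$$
It factors through the sheafification of $\cP$, so it can be applied to $\cF|_D$. The result is supported on the compact set $\pi(D)$, and sections over compact sets commute with filtered colimits. We therefore obtain sheaves $w_s(\cF)$ on $X$ for all small $s>0$, with the stated singular support.

In the same way, the natural maps $w_s(\cG)\to\cG$ glue to a map of microsheaves $w_s(\cF)\to\cF$ over $D$. Its cone is locally $\Psi_s\cG$, so it is an isomorphism away from $\psi_s\Lambda$.
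\end{proof}

\end{document}
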